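# Rankings, Trees, and Dimensionality: Optimal Tree Embeddings from Ordinal Preferences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that probabilistic tree embeddings can be built without seeing any distance. Suppose that voters and $m$ candidates lie in an unknown metric space, and that everyone, candidates included, ranks the candidates by proximity. From the rankings alone, we sample in polynomial time a spanning tree with expected stretch $O(\log m)$, and a hierarchical clustering of the candidates with the same guarantee. This matches the bound of Fakcharoenphol, Rao, and Talwar, which is optimal even when the metric is known. It holds even if an adversary chooses the metric after seeing the tree.

The construction also adapts to dimensionality. If the candidates' rankings are consistent with some metric of doubling dimension $D$, then the stretch of the hierarchy exceeds $t$ with probability $O(D/t)$. As consequences we obtain distortion $O(\log m)$ for Steiner forest, buy-at-bulk network design, capacitated assignment, and apportionment. The last two have constant distortion in bounded dimension when the cost is a fixed power of the distance with exponent below one.

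## 1. Introduction

A mechanism that collects rankings must act without knowing how strong the underlying preferences are. The *distortion* of Procaccia and Rosenschein [21] measures what this costs. In its metric form [4], voters and candidates are points of a hidden metric space, and each voter ranks nearer candidates higher. For electing one candidate the loss is a small constant: exactly $3$ for deterministic rules [15], and slightly above $2$ for randomized ones [10].

Many collective decisions produce more than a single winner. We may have to assign people to facilities, distribute seats among parties, or build a network. Such problems have mostly been studied one at a time. One general lesson is that geometry matters. Anagnostides, Fotakis, and Patsilinakos [2] showed that the distortion of STV improves in spaces of low doubling dimension, and that the optimal deterministic distortion improves in *ultrametrics*, which are the metrics of hierarchical clusterings.

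When distances are known, there is a standard way to exploit this lesson. Every $m$-point metric can be approximated by a random ultrametric, or a random tree, with expected stretch $O(\log m)$ [8, 14]. One then solves the problem on the tree. For many problems, this last step needs only the shape of the tree and not its edge lengths. The embedding itself, however, compares distances with numerical thresholds at every step.

**Question 1.** *Can a low-stretch random tree be constructed from rankings alone?*

Rankings leave a great deal undetermined. The uniform metric is consistent with every profile, and so is any increasing concave transformation of the true metric. A pair may be negligible in one consistent metric and as long as the diameter in another. A single tree must serve all of them. The results of [2] also suggest a second question.

**Question 2.** *Can such a construction benefit from low dimensionality without being told the metric or its dimension?*

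We answer both questions affirmatively.

### 1.1. Overview of Results

We work in the model where the candidates also cast ballots. It includes the setting in which every point ranks all the others [5, 9]. The *stretch* of a pair is the worst ratio, over all metrics consistent with the ballots, between its distance in our structure and its true distance. Section 2 gives the definitions.

**Theorem 1.1.** *There is a polynomial-time randomized rule that reads only the rankings and outputs a hierarchy $H$ on the candidates and a spanning tree $T$ on the voters. For all distinct candidates $u,v$ and every voter $i\neq v$,*
$$\mathbb E[\mathrm{str}_H(u,v)]=O(\log m),\qquad \mathbb E[\mathrm{str}_T(i,v)]=O(\log m).$$

Both bounds are optimal, even for rules that know the metric. Thus ordinal information costs only a constant factor in this problem. Moreover, the worst case over metrics is taken *inside* the expectation. By averaging, for any weights on the pairs, there is a single tree whose average stretch is $O(\log m)$ in all consistent metrics simultaneously.

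**Theorem 1.2.** *Suppose that the candidates' rankings are consistent with some metric on the candidates of doubling dimension $D$. Then the same hierarchy satisfies, for all distinct candidates $u,v$, all $t>0$, and all $\theta\in(0,1)$,*
$$\Pr[\mathrm{str}_H(u,v)>t]=O(D/t),\qquad \mathbb E[\mathrm{str}_H(u,v)^\theta]=O\!\left(\frac{D^\theta}{1-\theta}\right).$$

These theorems give a general way of designing low-distortion mechanisms. Section 5 derives the following.

**Corollary 1.3.** *Steiner forest, buy-at-bulk network design, capacitated assignment, and apportionment admit polynomial-time randomized mechanisms with distortion $O(\log m)$. If costs are distances raised to a power $\theta<1$, the last two have distortion $O(D^\theta/(1-\theta))$.*

The candidates' ballots cannot be dispensed with. Without them, no tree has finite stretch in general (Proposition 4.6). Our results therefore do not settle the corresponding problems in which candidates are silent.

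*High-Level Intuition.* If $x$ likes $a$ and $b$ at least as much as $y$, then $d(a,b)\le 2d(x,y)$ in every consistent metric. Counting the doubling steps needed to grow from a pair to a set $S$ therefore gives an ordinal estimate of how short the pair can be relative to $S$.

One might expect this estimate to be crude, because every step allows a factor of two. Our main observation is that it satisfies the triangle inequality along paths of *any* length, up to a single factor of $4$. So every cluster carries an ordinal metric, which we can partition by classical methods. This metric changes from one cluster to the next. A second lemma shows that the changes are compatible enough for the losses to telescope.

### 1.2. Related Work

Probabilistic tree embeddings originate with Alon, Karp, Peleg, and West [1] and Bartal [8]. The optimal bound is due to Fakcharoenphol, Rao, and Talwar [14]. Our partitioning step is a weighted version of the scheme of Calinescu, Karloff, and Rabani [11], analyzed through ratios of ball sizes as in [14, 18]. The use of nets to obtain a dependence on the doubling dimension is standard; see [16]. Recursively cutting a set in an auxiliary metric is the idea behind spreading metrics [13, 22]. All these works use numerical lengths. The new ingredients here are Lemmas 3.3 and 3.5, which supply suitable lengths from rankings. To our knowledge, no ordinal tree embedding with polylogarithmic stretch has been published.

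Anshelevich and Sekar [5] study ordinal algorithms for graph problems with maximization objectives. Burkhardt et al. [9] study clustering from rankings together with a few distance queries. Anshelevich and Zhu [6] obtain constant distortion for facility assignment when the distances between facilities are known exactly; we need only their order, as seen from each facility.

For matching with silent items, Anari, Charikar, and Ramakrishnan [3] prove a lower bound of $\Omega(\log n)$ and an upper bound of $O(n^2)$. Charikar et al. [12] recently obtained a sublinear, but still polynomial, upper bound. Those results use less information than ours.

## 2. Preliminaries

Let $V$ be a finite set of voters, and let $C\subseteq V$ be a set of $m\ge2$ candidates. Each $i\in V$ submits a strict ranking of $C$, and each candidate ranks itself first. We write $a\succeq_i b$ if $a=b$ or $i$ ranks $a$ above $b$, and $\mathrm{top}(i)$ for the first choice of $i$.

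A pseudometric $d$ on $V$ is *consistent* if $a\succeq_i b$ implies $d(i,a)\le d(i,b)$. The *distortion* of a mechanism is the worst ratio, over profiles and consistent $d$, between its expected cost and the optimal cost. For every voter $i$ and candidate $a$, the triangle inequality gives
$$d(\mathrm{top}(i),a)\le 2d(i,a).\tag{1}$$

A *hierarchy* $H$ is a family of subsets of $C$, called clusters, in which any two are nested or disjoint. It contains $C$ and all singletons. Let $L(u,v)$ be the smallest cluster containing $u$ and $v$. Then $\mathrm{diam}_d L(u,v)$ is an ultrametric that dominates $d$, with zero distances allowed. For a spanning tree $T$ on $V$, let $d_T(i,a)$ be the total $d$-length of the path from $i$ to $a$.

**Definition 2.1 (Stretch).** The quantity $\mathrm{str}_H(u,v)$ is the least $s\in[0,\infty]$ such that $\mathrm{diam}_d L(u,v)\le s\cdot d(u,v)$ for every consistent $d$. Likewise, $\mathrm{str}_T(i,a)$ is the least $s$ such that $d_T(i,a)\le s\cdot d(i,a)$ for every consistent $d$. If no finite $s$ works, the stretch is infinite.

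**Definition 2.2 (Doubling Dimension).** A metric, with positive distances between distinct points, has doubling dimension at most $D$ if every subset can be covered by at most $2^D$ sets of at most half its diameter.

This agrees up to a constant factor with the definition by balls used in [2].

## 3. An Ordinal Notion of Scale

For candidates $x,y$, let $B(x,y):=\{z\in C: z\succeq_x y\}$. A *pair* is a set $e=\{x,y\}\subseteq C$, possibly with $x=y$, and we write $d(e):=d(x,y)$.

**Definition 3.1.** The pair $\{x,y\}$ *covers* a set $S\subseteq C$ if $S\subseteq B(x,y)$ or $S\subseteq B(y,x)$. A *chain of length* $k\ge1$ from $e$ to $S$ is a sequence of pairs $e=e_0,\dots,e_{k-1}$ in which each pair covers the next and the last covers $S$. We set
$$\rho(e;S):=2^{-k},$$
where $k$ is the least length of such a chain. If there is no chain, $\rho(e;S):=0$.

The function $\rho$ depends only on the rankings. It can be computed by breadth-first search over the $O(m^2)$ pairs. Every pair covers itself, and $\rho(e;S)=1/2$ exactly when $e$ covers $S$.

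**Observation 3.2.** *For all pairs $e,f$ and nonempty sets $S'\subseteq S\subseteq C$:*

*(a) $\rho(e;S)\cdot\mathrm{diam}_d S\le d(e)$ for every consistent $d$;*

*(b) $\rho(e;S)\ge\rho(e;f)\,\rho(f;S)$;*

*(c) $\rho(e;S')\ge\rho(e;S)$;*

*(d) if $x\in S$ and $y$ is the least preferred member of $S$ for $x$, then $\{x,y\}$ covers $S$.*

*Proof.* A set covered by $e$ lies in a ball of radius $d(e)$, so its diameter is at most $2d(e)$. Iterating this gives (a). Concatenating chains gives (b). Parts (c) and (d) are immediate. ∎

### 3.1. The Triangle Inequality

The next lemma is the basis of the construction. Its constant does not depend on the length of the path.

**Lemma 3.3 (Halving).** *Let $z_0,\dots,z_N$ be candidates, where $N\ge1$. Put $e_s:=\{z_{s-1},z_s\}$ and $f:=\{z_0,z_N\}$. Then, for every nonempty $S\subseteq C$,*
$$\rho(f;S)\le4\sum_{s=1}^N\rho(e_s;S).$$

*Proof.* By Observation 3.2(b), it suffices to show that $\sum_s\rho(e_s;f)\ge1/4$. For $N=1$ the sum equals $1/2$. For $N\ge2$ we prove a stronger statement by induction on $N$, in which the two end terms count for half:
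$$W:=\tfrac12\rho(e_1;f)+\sum_{1<s<N}\rho(e_s;f)+\tfrac12\rho(e_N;f)\ \ge\ \tfrac14 .$$

**Case I:** $z_N\succeq_{z_1}z_0$ or $z_0\succeq_{z_{N-1}}z_N$. Then $e_1$ or $e_N$ covers $f$, and its term alone contributes $1/4$.

**Case II:** $z_1$ strictly prefers $z_0$ to $z_N$, and $z_{N-1}$ strictly prefers $z_N$ to $z_0$. This forces $N\ge3$. The preference switches somewhere along the path, so there is an index $2\le s\le N-1$ with
$$z_0\succeq_{z_{s-1}}z_N\qquad\text{and}\qquad z_N\succeq_{z_s}z_0 .$$
Consequently both $f':=\{z_0,z_s\}$ and $f'':=\{z_{s-1},z_N\}$ cover $f$.

Consider the paths $z_0,\dots,z_s$ and $z_{s-1},\dots,z_N$. Each has at least two and fewer than $N$ edges. Let $W'$ and $W''$ be their weighted sums, taken with respect to $f'$ and $f''$. By induction, both are at least $1/4$.

By Observation 3.2(b), every pair $e$ satisfies $\rho(e;f)\ge\frac12\rho(e;f')$ and $\rho(e;f)\ge\frac12\rho(e;f'')$. The two paths share only the edge $e_s$, which has weight $1/2$ in each of $W'$ and $W''$ and weight $1$ in $W$. Every other edge keeps its weight. Hence $W\ge(W'+W'')/2\ge1/4$. ∎

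For $|S|\ge2$, let $\mu_S$ be the shortest-path pseudometric on $C$ in which each edge $e$ has length $\rho(e;S)$. Lemma 3.3 gives the following.

**Corollary 3.4.** *For distinct candidates $x,y$,*
$$\mu_S(x,y)\le\rho(\{x,y\};S)\le4\mu_S(x,y).$$
*In particular, by Observation 3.2(d), the $\mu_S$-diameter of $S$ is at least $1/8$.*

### 3.2. Changing the Scale

We next compare the scales of nested sets. If $S'$ is small relative to $S$, and $e$ is small relative to $S'$, then the two gains multiply.

**Lemma 3.5 (Nesting).** *Let $u\in S'\subseteq S$, let $y$ be the least preferred member of $S'$ for $u$, and put $g:=\{u,y\}$. If $e=\{u,v\}$ with $v\succeq_u y$, then*
$$\rho(e;S)\le64\,\rho(e;S')\,\rho(g;S).$$

*Proof.* Let $Z:=B(u,y)$. This set contains $S'$ and $e$, and $g$ covers every subset of it. We may assume that $\rho(e;S)=2^{-k}>0$. Let $e_0,\dots,e_{k-1}$ be a shortest chain from $e$ to $S$.

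**Case I: every $e_t$ lies in $Z$.** Then $g$ covers $e_{k-1}$, so $\rho(g;S)\ge1/4$. The claim follows from Observation 3.2(c).

**Case II: the chain leaves $Z$.** Let $j\ge1$ be the first index with $e_j\not\subseteq Z$, and choose $b\in e_j\setminus Z$. Since $g$ covers $e_{j-1}$, the sequence $g,e_{j-1},\dots,e_{k-1}$ is a chain to $S$. Therefore
$$\rho(g;S)\ge2^{-(k-j+2)}.\tag{2}$$

For $0\le t<j$, write $e_t=\{x_t,x_t'\}$ so that $e_{t+1}\subseteq B(x_t,x_t')$, and put $x_j:=b$. Consider the path $u,x_0,x_1,\dots,x_j$. Its first edge is covered by $e_0$, and its edge $\{x_t,x_{t+1}\}$ is covered by $e_t$. Thus these edges are reached from $e$ by chains of lengths $1$ and $t+1$, respectively. By Observation 3.2(b),
$$\rho(\{u,x_0\};S')\le2\rho(e;S'),\qquad \rho(\{x_t,x_{t+1}\};S')\le2^{t+1}\rho(e;S').$$
These upper bounds sum to $2^{j+1}\rho(e;S')$.

Since $b\notin Z$, the pair $\{u,b\}$ covers $S'$. Lemma 3.3 now gives $1/2\le4\cdot2^{j+1}\rho(e;S')$, that is, $\rho(e;S')\ge2^{-(j+4)}$. Multiplying by (2) yields $\rho(e;S')\rho(g;S)\ge2^{-(k+6)}$, as required. ∎

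## 4. Trees from Rankings

Throughout this section, $\delta:=2^{-15}$. We have not tried to optimize constants.

### 4.1. Splitting a Cluster

We build $H$ from the top down, starting with $C$. Consider a cluster $S$ with $|S|\ge2$. For $u\in S$, let $\beta_S(u)$ be the fraction of the members of $S$ within $\mu_S$-distance $\delta/8$ of $u$. Let $N_S\subseteq S$ be a maximal set whose pairwise $\mu_S$-distances exceed $\delta/4$. By Corollary 3.4, $|N_S|\ge2$. Define a probability distribution on $S$ by
$$\pi(c):=\frac1{2|S|}+\frac{\mathbf 1[c\in N_S]}{2|N_S|}.$$
The children of $S$ are obtained as follows.

1. Form a list of centers. It starts with a point $c_0$ maximizing $\beta_S$. It continues with all of $S$, in the order given by sampling without replacement with probabilities proportional to $\pi$.
2. Independently, draw $r$ uniformly from $[\delta/2,\delta]$.
3. Assign each member of $S$ to the first center in the list within $\mu_S$-distance $r$ of it. The nonempty classes are the children.

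Every child has $\mu_S$-diameter at most $2\delta$, so it is a proper subset of $S$. Hence there are at most $m-1$ splits, and the construction takes polynomial time.

**Lemma 4.1.** *If $u,v\in S$ and $\mu_S(u,v)\le\delta/4$, then the split separates $u$ and $v$ with probability at most*
$$\frac8\delta\,\mu_S(u,v)\,\ln\min\left\{\frac1{\beta_S(u)},\,|N_S|\right\}.$$

*Proof.* Write $\mu:=\mu_S$ and $\beta:=\beta_S(u)$. If $\beta>1/2$, then the balls of radius $\delta/8$ around $u$ and $c_0$ intersect. Both $u$ and $v$ are then within $\delta/2$ of $c_0$, and they are never separated.

Assume now that $\beta\le1/2$, so that $\Lambda:=\min\{1/\beta,|N_S|\}\ge2$. The pair is separated only if the first center within distance $r$ of at least one of $u,v$ is within distance $r$ of exactly one. For a fixed center, the latter event has probability at most $p:=2\mu(u,v)/\delta$ over the choice of $r$. In particular, $c_0$ contributes at most $p$.

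Sort $S$ as $c_1,c_2,\dots$ by distance to $\{u,v\}$. Let $I=\{c_1,\dots,c_b\}$ consist of the points at distance at most $\delta/4$ from this pair. These points are within $r$ of both $u$ and $v$, so they contribute nothing.

For $j>b$, the center $c_j$ can be responsible only if it precedes $c_1,\dots,c_{j-1}$ in the random order. This event is independent of $r$ and has probability $\pi(c_j)/\sum_{l\le j}\pi(c_l)$. These probabilities sum to at most $\ln(1/\pi(I))$.

Finally, $I$ contains a $\beta$ fraction of $S$ and, by maximality, a point of $N_S$. Thus $\pi(I)\ge1/(2\Lambda)$. The total probability is at most $p(1+\ln2\Lambda)\le4p\ln\Lambda$. ∎

**Lemma 4.2.** *Let $S'$ be a child of $S$, let $u\in S'$, and let $e=\{u,v\}$ with $v\ne u$.*

*(a) If $v\in S'$ or $\rho(e;S')<1/2$, then $\rho(e;S)\le\rho(e;S')/64$.*

*(b) If $u$ and $v$ lie in a common child of $S'$, then $\mu_S(u,v)\le\delta/8$.*

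*Proof.* Let $y$ and $g$ be as in Lemma 3.5. Either hypothesis of (a) implies $v\succeq_u y$. Indeed, if $y\succ_u v$, then $v\notin S'$ and $e$ covers $S'$. Since $v\ne u$, it follows that $y\neq u$. The pair $g$ lies in $S'$, so Corollary 3.4 gives $\rho(g;S)\le8\delta$. Lemma 3.5 proves (a), because $512\delta=1/64$.

For (b), Corollary 3.4 applied to $S'$ gives $\rho(e;S')\le8\delta$. By (a), $\mu_S(u,v)\le\rho(e;S)\le\delta/8$. ∎

### 4.2. Main Result

Fix distinct candidates $u,v$ and put $e:=\{u,v\}$. Let $C=S_0\supset S_1\supset\cdots$ be the clusters containing $u$, continued by $S_k=\{u\}$ after the singleton is reached. Let $\tau$ be the last index with $v\in S_\tau$, so that $S_\tau=L(u,v)$. Define
$$\rho_k:=\rho(e;S_k),\qquad \sigma:=1/\rho_\tau .$$
Points at $\mu_S$-distance zero are never separated, so $\rho_\tau>0$. By Observation 3.2(a),
$$\mathrm{str}_H(u,v)\le\sigma.\tag{3}$$

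**Claim 4.3.** $\mathbb E[\sigma]\le(4+16\ln m)/\delta$.

*Proof.* The event $\rho_\tau>\delta/4$ contributes at most $4/\delta$.

Put $\beta_k:=\beta_{S_k}(u)$, with $\beta_k:=1$ if $S_k$ is a singleton. Condition on $S_0,\dots,S_k$, and suppose that $v\in S_k$ and $\rho_k\le\delta/4$. By Lemma 4.1, the event $\tau=k$ has conditional probability at most $(8/\delta)\rho_k\ln(1/\beta_k)$. On this event $\sigma=1/\rho_k$. Summing over $k$, we obtain
$$\mathbb E[\sigma]\le\frac4\delta+\frac8\delta\,\mathbb E\Big[\sum_{k\ge0}\ln\frac1{\beta_k}\Big].$$
By Lemma 4.2(b), $\beta_k\ge|S_{k+2}|/|S_k|$. For every outcome, the sum therefore telescopes to at most $\ln|S_0|+\ln|S_1|\le2\ln m$. ∎

We now define the spanning tree, using the heavy-path rule [23]. A singleton is its own *leader*. Every other cluster $S$ designates one of its largest children and inherits that child's leader. The leaders of the remaining children are joined by edges to the leader of $S$. This gives a spanning tree on $C$. We complete it to $T$ by joining every $i\in V\setminus C$ to $\mathrm{top}(i)$.

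**Claim 4.4.** $\mathrm{str}_T(u,v)\le3\sigma+4\log_2m$.

*Proof.* Fix a consistent $d$, and walk from $u$ to the leader of $S_\tau$ through the leaders of the clusters containing $u$. The walk uses an edge at level $k\ge\tau$ only if $S_{k+1}$ is not the designated child of $S_k$. In that case $|S_{k+1}|\le|S_k|/2$, so there are at most $\log_2m$ such levels. The edge at level $k$ lies inside $S_k$, and hence has length at most $d(e)/\rho_k$.

The levels with $\rho_k=1/2$ contribute at most $2d(e)\log_2m$. Since $\rho_k$ is nondecreasing, the other levels belong to an interval starting at $\tau$ on which $\rho_k<1/2$. By Lemma 4.2(a), $\rho_k$ grows by a factor of at least $64$ at each step of this interval. These levels therefore contribute at most $\frac{64}{63}\sigma\,d(e)$.

The same bound holds for the walk from $v$. Adding the two bounds proves the claim. ∎

*Proof of Theorem 1.1.* For pairs of candidates, combine (3) with Claims 4.3 and 4.4. For $i\in V\setminus C$, we have $d_T(i,v)=d(i,\mathrm{top}(i))+d_T(\mathrm{top}(i),v)$. By (1), this gives $\mathrm{str}_T(i,v)\le1+2\,\mathrm{str}_T(\mathrm{top}(i),v)$, where the last stretch is zero if $\mathrm{top}(i)=v$. ∎

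### 4.3. Doubling Metrics

*Proof of Theorem 1.2.* Let $d^*$ be a consistent metric on $C$ of doubling dimension $D$. Note that $D\ge1$, since $m\geq 2$. By Observation 3.2(a) and Corollary 3.4, distinct points of $N_S$ are at $d^*$-distance greater than $2^{-17}\mathrm{diam}_{d^*}S$. Applying Definition 2.2 seventeen times gives $|N_S|\le2^{17D}$, so $\ln|N_S|\le12D$.

Let $t\ge4/\delta$. Conditioning as in Claim 4.3, but using the second bound in Lemma 4.1, we get
$$\Pr[\sigma>t]\le\frac{96D}{\delta}\,\mathbb E\Big[\sum_{k\le\tau}\rho_k\,\mathbf 1[\rho_k<1/t]\Big].$$
By Lemma 4.2(a), $\rho_k\le\rho_{k+1}/64$ for $k<\tau$. The sum is therefore at most $2/t$. Thus $\Pr[\sigma>t]\le K/t$ with $K:=192D/\delta$. For $t<4/\delta$ this inequality is trivial.

Finally,
$$\mathbb E[\sigma^\theta]\le\int_0^\infty\theta t^{\theta-1}\min\{1,K/t\}\,dt=\frac{K^\theta}{1-\theta}.$$
Both assertions now follow from (3). ∎

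The metric $d^*$ was used only to bound $|N_S|$. Once some low-dimensional metric explains the candidates' rankings, the guarantee holds for *all* consistent metrics.

### 4.4. The Lower Bound

Bartal [8] showed that there are $m$-point metrics for which every distribution over dominating tree metrics stretches some pair by $\Omega(\log m)$ in expectation. Since $d_T$ dominates $d$, the bound for $T$ in Theorem 1.1 is optimal. For hierarchies, the line already suffices. We include the standard argument, which also shows that the tail in Theorem 1.2 has the right order in $t$.

**Proposition 4.5.** *Let the candidates be $1,\dots,m$ on the line. For every hierarchy and every integer $1\le t\le m$, at least $m/t-1$ adjacent pairs have stretch at least $t$. Consequently, every random hierarchy gives some pair expected stretch $\Omega(\log m)$.*

*Proof.* The maximal clusters of diameter less than $t$ partition $C$ into at least $m/t$ parts. At least $m/t-1$ adjacent pairs lie in different parts, and each of them has $\mathrm{diam}\,L\ge t$. Summing over $t$ shows that the average stretch of an adjacent pair is at least $\sum_{t=1}^m1/t-1$. ∎

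We also show that the candidates' ballots are needed.

**Proposition 4.6.** *If candidates submit no rankings, there is a profile in which every spanning tree gives some voter–candidate pair infinite stretch.*

*Proof.* Take three silent candidates $a,b,c$ and three further voters with rankings
$$i:\ a\succ b\succ c,\qquad j:\ b\succ c\succ a,\qquad l:\ c\succ a\succ b.$$
Placing $i,a,b$ at $0$, the voter $j$ at $1$, and $l,c$ at $2$ gives a consistent pseudometric. If both $(i,a)$ and $(i,b)$ have finite stretch, their tree paths must stay at $0$. Hence $\{i,a,b\}$ induces a connected subtree.

By symmetry, if all stretches are finite, the same holds for $\{j,b,c\}$ and $\{l,c,a\}$. These three subtrees together contain a cycle, a contradiction. ∎

## 5. Distortion through Trees

This section proves Corollary 1.3. In each application, the solution is computed from the shape of $T$ or $H$, without reference to lengths.

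### 5.1. Network Design

A *link* joins a voter to a candidate. We are given a set of demands, each a pair of points of $V$, and must route each demand along a path of links. A link $e$ carrying a set $J_e$ of demands costs $d(e)F(J_e)$. Here $F$ is monotone and subadditive, with $F(\emptyset)=0$.

Steiner tree and Steiner forest correspond to $F(J)=1$ for all nonempty $J$. Buy-at-bulk corresponds to a concave function of the total demand.

**Corollary 5.1.** *Routing every demand along its path in $T$ has distortion $O(\log m)$.*

*Proof.* We follow Awerbuch and Azar [7]. Let $(J_e)$ describe an optimal routing. The tree path of a demand is contained in the union of the tree paths of the links on its optimal route. By monotonicity and subadditivity, the routing along $T$ costs at most $\sum_eF(J_e)\,d_T(e)$. Taking expectations and applying Theorem 1.1 completes the proof. ∎

The tree depends on neither $F$ nor the demands. The guarantee therefore also holds when demands arrive online, from an oblivious adversary.

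### 5.2. Assignment and Apportionment

Fix $\theta\in(0,1]$ and a set $A\subseteq V$ of $n$ voters to be served. A *plan* is a nonnegative matrix $(x_{ia})$ with $\sum_ax_{ia}=1$ for every $i\in A$. Its cost is $\sum_{i,a}x_{ia}d(i,a)^\theta$. We consider two problems.

- In *capacitated assignment*, candidate $a$ has a given integer capacity $\kappa_a$, with $\sum_a\kappa_a\ge n$. We seek an integral plan with $\sum_ix_{ia}\le\kappa_a$ for all $a$.
- In *apportionment*, the candidates are parties. We choose nonnegative integers $q_a$ summing to a given number $k$ of seats, and a plan with $\sum_ix_{ia}=q_an/k$ for all $a$. Thus every seat represents the same mass of voters, as in Monroe's rule [20].

**Corollary 5.2.** *Both problems admit mechanisms with distortion $O(\log m)$ for $\theta=1$, and $O(D^\theta/(1-\theta))$ for $\theta<1$.*

*Proof.* Place each voter $i$ at the leaf $\mathrm{top}(i)$ of $H$. Let $n_S$ be the number of voters of $A$ placed in $S$. For a plan $x$, define
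$$h(x):=\sum_{i,a}x_{ia}\big(\mathrm{diam}_dL(\mathrm{top}(i),a)\big)^\theta .$$
Let $x^*$ be an optimal plan, with cost $\mathrm{OPT}$. Since $t\mapsto t^\theta$ is subadditive, every plan $x$ costs at most $\mathrm{OPT}+h(x)$. By (1) and Theorems 1.1 and 1.2, $\mathbb E[h(x^*)]$ is at most the claimed factor times $\mathrm{OPT}$. It therefore suffices to find a plan with $\mathbb E[h(x)\mid H]\le2h(x^*)$.

For a cluster $S\ne C$ with parent $P$, put $w_S:=(\mathrm{diam}_dP)^\theta-(\mathrm{diam}_dS)^\theta\ge0$. Let $\mathrm{out}_x(S)$ and $\mathrm{in}_x(S)$ be the masses that $x$ sends out of and into $S$. Telescoping from either endpoint gives
$$h(x)=\sum_Sw_S\,\mathrm{out}_x(S)=\sum_Sw_S\,\mathrm{in}_x(S).\tag{4}$$

*Assignment.* Process the clusters from the bottom up. In each cluster, assign as many of its unassigned voters as possible to its unused capacity. Writing $\kappa_S:=\sum_{a\in S}\kappa_a$, this gives $\mathrm{out}_x(S)=(n_S-\kappa_S)_+$. No feasible plan sends less out of $S$, so $h(x)\le h(x^*)$.

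*Apportionment.* We use systematic sampling [17]. List the candidates in depth-first order of $H$, and give them consecutive half-open intervals in $[0,k)$, of lengths $kn_{\{a\}}/n$. Draw $\xi$ uniformly from $[0,1)$, and award a seat at each of the points $\xi,\xi+1,\dots,\xi+k-1$. Then apply the bottom-up procedure, fractionally, with capacities $q_an/k$.

Every cluster $S$ occupies an interval. Let $\varphi$ be the fractional part of $kn_S/n$. The cluster receives $\lfloor kn_S/n\rfloor$ seats with probability $1-\varphi$, and one more otherwise. Hence
$$\mathbb E[\mathrm{out}_x(S)\mid H]=\frac nk\,\varphi(1-\varphi)\le\frac nk\min\{\varphi,1-\varphi\}\le\mathrm{out}_{x^*}(S)+\mathrm{in}_{x^*}(S).$$
The last step holds because the optimum also gives $S$ a whole number of seats. By (4), $\mathbb E[h(x)\mid H]\le2h(x^*)$. ∎

The logarithm is unavoidable for the embedding, but it need not be for an individual problem. This leaves the following question.

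**Question 3.** *Do Steiner forest or apportionment, with linear costs, admit constant distortion when the candidates cast ballots?*
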